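\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\neigh}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BLle}{BL_{\le\eps}}

\begin{document}

\title{\textbf{Maximal Independent Set in Optimal Time\\ over Noisy Beeping and Radio Networks}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Computing a maximal independent set (MIS) is the central task of the beeping model. For devices that cannot listen while they beep, the best algorithms on general $n$-node graphs take $O(\log^2 n)$ rounds, with or without noise. The lower bound is $\Omega(\log n)$.

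We close this gap. We give an algorithm that finds an MIS of any graph in $O(\log n)$ rounds with high probability, even if every observation is wrong with a constant probability $\eps<1/2$. Each node keeps a single counter, and needs no information about the network in order to converge. With probability $1-\delta$, a node of degree~$d$ reaches its final output within $O(\log d+\log(1/\delta))$ rounds.

The errors of different nodes may be arbitrarily correlated. This lets us treat radio collisions as noise, and so settle the complexity of MIS in radio networks of arbitrary topology. It is $\Theta(\log n)$ with collision detection and $\Theta(\log^2 n)$ without it, where the previous upper bounds were $O(\log^2 n)$ and $O(\log^3 n)$. In terms of the maximum degree~$\Delta$, the bound without collision detection is $O(\log n\log\Delta)$, which we show is tight for all $\Delta\ge\log^2 n$. For noisy beeping networks we also obtain $(\Delta+1)$-coloring in $O(\Delta\log n)$ rounds, and leader election in an optimal $O(D+\log n)$ rounds on bounded-independence graphs of diameter~$D$.
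\end{abstract}

\section{Introduction}

While the nervous system of a fly develops, certain cells are selected so that no two of them touch and every other cell touches one of them. Afek et al.~\cite{AABHBB11} observed that these cells compute a \emph{maximal independent set} (MIS), and that they do so with very primitive communication. The beeping model~\cite{CK10} captures such communication. In each round a node either beeps or listens, and a listener learns only whether some neighbor beeped. This model is denoted~$BL$.

Ashkenazi, Gelles, and Leshem~\cite{AGL22} argued that devices this simple cannot be expected to sense the channel reliably. In their \emph{noisy} beeping model $BL_\eps$, each observation is flipped independently with probability~$\eps$. They showed that every protocol of polynomial length can be protected from noise at the cost of an $O(\log n)$ factor. This is tight for coloring a clique. For MIS it gives $O(\log^2 n)$ rounds against a lower bound of $\Omega(\log n)$, and they left that gap open.

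The gap is there even without noise. MIS can be solved in $O(\log n)$ rounds if a node can hear its neighbors \emph{while it beeps}~\cite{JSX16}, but the best bound in $BL$ is $O(\log^2 n)$. Radio networks have a logarithmic gap as well, both with collision detection~\cite{BDD25} and without it~\cite{Dav23a}. The extra factor has the same cause in all four models. The algorithms have $\Theta(\log n)$ phases, and in each phase some nodes join the MIS irrevocably. Before a node does so, it must be almost sure that no neighbor is joining too, and this takes $\Theta(\log n)$ trials.

We avoid this cost by never making an irrevocable decision. The same rounds then serve both to choose the members of the MIS and to gain confidence in the choice.

\subsection{Results and Techniques}

Table~\ref{tbl:summary} in Section~\ref{sec:applications} compares our bounds with the earlier ones.

\subsubsection{Noise-resilient MIS in optimal time}

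Our main result is that neither noise nor the inability to listen while beeping increases the asymptotic complexity of MIS.

\begin{theorem}[main, informal]\label{thm:main-inf}
For every constant $\eps\in[0,1/2)$, computing an MIS with high probability in a noisy beeping network of arbitrary topology takes $\Theta(\log n)$ rounds. Moreover, with probability $1-\delta$, a node of degree $d$ has a correct output at all times after round $O(\log(d+2)+\log(1/\delta))$. The upper bounds hold even if the errors of different nodes are arbitrarily correlated.
\end{theorem}

The per-node bound equals the one Ghaffari~\cite{Gha16} obtained with reliable message passing. The nodes need a bound on~$n$ only if they are to halt. Given a polynomial bound on~$n$, the algorithm can also be run with $O(\log n)$ states per node. It then recovers from any configuration in $O(\log n)$ rounds, and keeps its output for polynomially many rounds (Corollary~\ref{cor:stab}).

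The algorithm is short. Each node $v$ has a weight $w_v>0$ and beeps with probability proportional to $\min(1,w_v)$. When it listens, it multiplies its weight by a constant if it hears silence, and divides it by that constant if it hears a beep. When it beeps, it raises its weight to $\max(w_v,1)$ with a small constant probability, without knowing whether it beeped alone. The output is the set of nodes of weight at least~$1$.

Multiplicative updates of this kind come from Jeavons, Scott, and Xu~\cite{JSX16} and from Ghaffari~\cite{Gha16}. Their analyses remove a winner and its neighbors from the graph. We cannot do that, since a winner may be mistaken and may be displaced much later. Instead we give each node $u$ a \emph{risk}, proportional to $1/w_u$ plus the total weight of its neighbors. Now fix a node~$v$. In every configuration, one of the following holds.
\begin{enumerate}
\item The node $v$ or one of its neighbors has a small risk. Then this risk contracts in expectation.
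\item With constant probability, such a node appears within a constant number of rounds.
\item A measure of the \emph{congestion} around $v$ contracts in expectation.
\end{enumerate}
The second and third cases adapt the golden-round argument of~\cite{Gha16}. In the first two cases the congestion may grow, but only by a constant factor in expectation. So a product of the smallest risk and the congestion, each raised to a suitable power, contracts in all three cases. This one potential pays for all mistaken winners, however long they last. The noise enters only through the error probabilities of single listeners, so no independence is needed.

\subsubsection{MIS in radio networks}

In a radio network, a listener receives a message only if exactly one of its neighbors transmits. With collision detection, such a network can run any $BL$ protocol. Without collision detection, the Decay procedure~\cite{BGI92} emulates a beeping round in $O(\log\Delta)$ rounds, where $\Delta$ is the maximum degree. However, each listener then errs with constant probability, and the errors are correlated. Earlier algorithms remove these errors by repeating Decay $\Theta(\log n)$ times. By Theorem~\ref{thm:main-inf}, we can leave them in.

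\begin{theorem}[radio networks, informal]\label{thm:radio-inf}
In radio networks of arbitrary unknown topology with synchronous wake-up, MIS takes $\Theta(\log n)$ rounds with collision detection. Without collision detection it takes $O(\log n\log\Delta)$ rounds, and this is optimal for every $\Delta\ge\log^2 n$.
\end{theorem}

With collision detection, the best previous bound was $O(\log^2 n)$, and Banasik et al.~\cite{BDD25} state the gap as open. Without it, Davies~\cite{Dav23a} gave an $O(\log^3 n)$-round algorithm, refined to $O(\log^2 n\log\Delta)$ in~\cite{BDD25}, against a lower bound of $\Omega(\log^2 n)$~\cite{FFM06,New14}. Our running time is also below the $O(\log^2 n\log\log n)$ bound of~\cite{BDD25} on \emph{energy}, the number of rounds in which a node is awake.

\subsubsection{Coloring and leader election}

The other two applications in~\cite{AGL22} are coloring and leader election. Their bounds are $O(\Delta\log n+\log^2 n)$ rounds for $O(\Delta+\log n)$ colors, and $O(D\log n+\log^2 n)$ rounds for leader election in diameter~$D$.

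\begin{theorem}[applications, informal]
In $BL_\eps$, given $\Delta$, a $(\Delta+1)$-coloring of any graph can be found in $O(\Delta\log n)$ rounds. On graphs of bounded independence, such as unit disk graphs, and given~$D$, a leader can be elected in $O(D+\log n)$ rounds.
\end{theorem}

The leader election bound is optimal even without noise. We do not determine the complexity of noisy leader election on general graphs.

\subsection{Related Work}

The first beeping algorithms for MIS take $O(\log^2 n)$ rounds or more, depending on the variant of the model~\cite{AABHBB11,AABCHK13}. When senders can detect collisions, $O(\log n)$ rounds suffice~\cite{JSX16}, and emulating this ability in $BL$ costs a logarithmic factor~\cite{CMRZ19}. Holzer and Lynch~\cite{HL16} adapted Ghaffari's algorithm to beeps, and obtained the per-node bound $O((\log\Delta+\log\frac1\delta)\log\frac1\delta)$.

The algorithm closest to ours is the self-stabilizing one of Giakkoupis, Turau, and Ziccardi~\cite{GTZ24}, which takes $O(\log n)$ rounds. It also keeps all nodes active, and it also lets a counter run past the point where the beeping probability saturates. It needs a noiseless channel and collision detection at the sender: a node jumps to the extreme counter value once it has \emph{verified} that it beeped alone. Our jumps are unverified, and our nodes never stop listening. Measuring confidence by a biased random walk is a classical idea in noisy computation~\cite{FRPU94}.

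For radio networks, optimal MIS algorithms were known on unit disk and bounded-independence graphs. They take $O(\log^2 n)$ rounds without collision detection~\cite{MW05,DK15} and $O(\log n)$ rounds with it~\cite{SW10}. The former also handle asynchronous wake-up, which we do not consider for radio networks.

Other work on noise in these models concerns general simulations. Efremenko, Kol, and Saxena~\cite{EKS20} proved that a logarithmic overhead is necessary in single-hop beeping networks with correlated noise. Davies~\cite{Dav23b} gave optimal simulations of message passing by noisy beeps. Censor-Hillel et al.~\cite{CHHZ19} studied simulations over radio networks that lose messages.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
The network is an undirected graph $G=(V,E)$ with $n$ nodes and maximum degree at most~$\Delta$. We write $\neigh_v$ for the set of neighbors of~$v$, and $\neigh_v^+=\neigh_v\cup\{v\}$. Logarithms are binary unless a base is shown. \emph{With high probability} means with probability at least $1-n^{-\Omega(1)}$. For our MIS and coloring algorithms the exponent can be any constant. Hidden constants may depend on~$\eps$, and we make no attempt to optimize them.

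\paragraph{The Beeping Model.}
Nodes are anonymous, have private random coins, and do not know the topology. Time proceeds in synchronous rounds, also called slots. In each slot a node beeps or listens. A node that beeps observes nothing. The \emph{correct} observation of a listener is ``beep'' if at least one neighbor beeps, and ``silence'' otherwise. In $BL$ all observations are correct.

\paragraph{Noise.}
In $BL_\eps$ each observation is flipped independently with probability~$\eps$. We work in a more general model, denoted $\BLle$, whose only requirement is the following.
\begin{quote}
Conditioned on the entire past and on all the coins that the protocol tosses in the current slot, each listener makes a wrong observation with probability at most~$\eps$.
\end{quote}
An adversary may thus choose the joint distribution of the errors in each slot after seeing the states and actions of all nodes. The coins tossed in a slot are independent of everything before that slot. Both $BL$ and $BL_\eps$ are special cases of $\BLle$. The nodes know the constant $\eps<1/2$.

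\paragraph{Radio Networks.}
In each round a node transmits a message or listens. A listener receives a message if exactly one of its neighbors transmits. With \emph{collision detection}, a listener can also tell no transmitting neighbor from several; without it, it cannot. A transmitter observes nothing in either case. All nodes start in the same round.

\paragraph{H\"older's Inequality.}
For nonnegative random variables $X,Y$ and $a,b\ge0$ with $a+b\le1$,
\begin{equation}\label{eq:holder}
\E[X^aY^b]\le(\E X)^a(\E Y)^b .
\end{equation}

\section{MIS in the Noisy Beeping Model}\label{sec:mis}

\subsection{The Algorithm}

Fix $\eps\in[0,1/2)$ and set
\[
\gamma=\frac{1-2\eps}{4}\in\Big(0,\frac14\Big],\qquad \lambda=1+2\gamma,\qquad \kappa=\gamma^3 .
\]
Algorithm~\ref{alg:mis} has one more parameter, a cap $\Lambda$, which is either $\infty$ or a positive integer power of~$\lambda$. Weights are integer powers of $\lambda$ between $1/\Lambda$ and~$\Lambda$. Theorem~\ref{thm:main-inf} uses $\Lambda=\infty$ and initial weights~$1$. A finite cap is needed only for Corollary~\ref{cor:stab}.

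\begin{algorithm}[ht]
\caption{MIS over $\BLle$: one slot at node $v$}\label{alg:mis}
\begin{algorithmic}[1]
\State With probability $p_v=(1-\gamma)\min(1,w_v)$, \emph{beep}; otherwise, \emph{listen}.
\If{$v$ beeped}
  \State With probability $\kappa$, set $w_v\gets\max(w_v,1)$. \Comment{$v$ is \emph{promoted}}
\ElsIf{$v$ heard silence}
  \State $w_v\gets\min(\lambda w_v,\Lambda)$
\Else
  \State $w_v\gets\max(w_v/\lambda,1/\Lambda)$
\EndIf
\State The current output of $v$ is $1$ if $w_v\ge1$, and $0$ otherwise.
\end{algorithmic}
\end{algorithm}

For a node $u$, define its \emph{neighborhood weight} and its \emph{risk} by
\[
W_u=\sum_{x\in\neigh_u}w_x,\qquad r_u=\frac1\gamma\Big(W_u+\frac1{w_u}\Big).
\]
Call $u$ \emph{secure} if $r_u<1$. A secure node has $w_u>1$ and $W_u<1$, so it outputs~$1$ and all its neighbors output~$0$. A node $v$ is \emph{settled} during a time interval if one fixed node of $\neigh_v^+$ is secure throughout the interval. If all nodes are settled during an interval, then the nodes that output~$1$ form an MIS, which does not change during the interval.

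Finally, let $\alpha=\kappa\gamma/16$ and $\tau=\alpha\kappa/10$, and define the \emph{congestion} of $v$ by
\[
\Phi_v=(1+W_v)^{1/2}\,(1+1/w_v)^{\alpha}\ \ge 1 .
\]
We write $\Phi_v(t)$ for its value after $t$ slots, and likewise for other quantities.

\begin{theorem}\label{thm:main}
For every $\eps\in[0,1/2)$ there are positive constants $C,c,\Lambda_0$ such that the following holds. Run Algorithm~\ref{alg:mis} in $\BLle$ on any graph, from any initial weights, with $\max(\Lambda_0,(\Delta+1)^2)\le\Lambda\le\infty$. Then for every node $v$ and all integers $t,R\ge0$,
\[
\Pr\big[v\text{ is not settled during }[t,t+R]\big]\le C\big(\Phi_v(0)\,e^{-ct}+\Lambda^{-1/8}+R\,\Lambda^{-1/2}\big).
\]
\end{theorem}

\subsection{Analysis}

Let $\xi=(\Delta+1)/\Lambda$. This is $0$ when $\Lambda=\infty$, and in general $\xi\le\Lambda^{-1/2}\le\Lambda_0^{-1/2}$. We choose $\Lambda_0$ after all other constants, so we may assume that $\xi$ is below any given positive constant that depends only on~$\eps$.

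In the lemmas we condition on an arbitrary past, and a prime denotes the value after one more slot. Let
\[
s_u=\prod_{x\in\neigh_u}(1-p_x)
\]
be the probability that no neighbor of $u$ beeps. Call $u$ \emph{blocked} if $s_u\le\gamma$, and \emph{open} otherwise.

The parameters were chosen so that $\eps+\gamma=\frac12-\gamma$. Also, a random factor that equals $\lambda$ with probability at most $\frac12-\gamma$, and $1/\lambda$ otherwise, has expectation at most
\begin{equation}\label{eq:factor}
\big(\tfrac12-\gamma\big)\lambda+\big(\tfrac12+\gamma\big)/\lambda=1-2\gamma^2 .
\end{equation}

We begin with the drift of a single weight.

\begin{lemma}\label{lem:drift}
For every node $u$:
\begin{enumerate}
\item[(i)] $\E w_u'\le2w_u$ and $1/w_u'\le2/w_u$. If $u$ listens, then $w_u'\le\lambda w_u$.
\item[(ii)] If $u$ is blocked, then $\E w_u'\le(1-\kappa)w_u+1/\Lambda$.
\item[(iii)] If $W_u\le\gamma$, then $\E[1/w_u']\le(1-\kappa)/w_u+1/\Lambda$.
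\end{enumerate}
\end{lemma}

\begin{proof}
A promotion has probability $\kappa p_u\le\kappa w_u$ and adds at most $1$ to the weight, so it adds at most $\kappa w_u$ in expectation. Beeping never lowers the weight, and listening changes it by a factor of at most $\lambda\le3/2$. This gives~(i).

Node $u$ listens with probability at least $\gamma$, independently of the actions of its neighbors. Suppose $u$ is blocked. Given that it listens, it hears silence with probability at most $s_u+\eps\le\frac12-\gamma$. The lower cap adds at most $1/\Lambda$ to the weight. By~\eqref{eq:factor},
\[
\E w_u'\le w_u-\gamma\cdot2\gamma^2w_u+\kappa w_u+1/\Lambda=(1-\kappa)w_u+1/\Lambda .
\]
Now suppose $W_u\le\gamma$. Given that $u$ listens, it hears a beep with probability at most $W_u+\eps\le\frac12-\gamma$. The upper cap adds at most $1/\Lambda$ to the inverse weight. By~\eqref{eq:factor}, $\E[1/w_u']\le(1-2\gamma^3)/w_u+1/\Lambda$, which gives~(iii).
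\end{proof}

The next three lemmas correspond to the three cases in the introduction.

\begin{lemma}\label{lem:secure}
Every node $u$ satisfies $\E r_u'\le2r_u$. If $u$ is secure, then $\E r_u'\le(1-\kappa)r_u+\xi/\gamma$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:drift}(i). If $u$ is secure, then $w_u>1$ and so $p_u=1-\gamma$. Hence every neighbor of $u$ is blocked. Also $W_u<\gamma$. Add up Lemma~\ref{lem:drift}(ii) for the neighbors and Lemma~\ref{lem:drift}(iii) for~$u$.
\end{proof}

\begin{lemma}\label{lem:chance}
There are an integer $L\ge1$ and a number $q>0$, depending only on $\eps$, with the following property. If the open nodes of $\neigh_v^+$ have total weight at least $\tau$, then with probability at least~$q$, some $u\in\neigh_v^+$ has $r_u\le1/2$ exactly $L$ slots later.
\end{lemma}

\begin{proof}
Let $h_j=(2/\gamma)(1-\gamma^2)^j$. Choose a positive integer $L_2$ with $\lambda^{L_2}\ge4/\gamma$, then a positive integer $L_1$ with $\lambda^{L_2}h_{L_1}\le\gamma/4$. Put $L=1+L_1+L_2$ and $\sigma=\gamma^{2/\gamma}$. By convexity, $1-(1-\gamma)y\ge\gamma^y$ for $y\in[0,1]$. Thus $s_u\ge\gamma^{W_u}$ for every node~$u$, and
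\begin{equation}\label{eq:silent}
W_u\le2/\gamma\quad\Longrightarrow\quad s_u\ge\sigma .
\end{equation}
We proceed in three stages.

\medskip\noindent\textit{Stage 1: a candidate appears (one slot).}
An open node $u$ has no neighbor of weight at least~$1$, since such a neighbor would block it. Hence $\gamma<s_u\le e^{-(1-\gamma)W_u}$, and so $W_u\le\ln(1/\gamma)/(1-\gamma)\le1/\gamma$.

Let $S$ be a minimal set of open nodes of $\neigh_v^+$ with $\sum_{u\in S}\min(1,w_u)\ge\tau$. It exists because $\tau\le1$, and by minimality the sum is at most~$2$. For $u\in S$, let $E_u$ be the event that $u$ is promoted, no neighbor of $u$ beeps, and no node of $S\setminus\neigh_u^+$ is promoted. (A promotion counts even if it leaves the weight unchanged.) The three conditions involve the coins of disjoint sets of nodes, so
\[
\Pr[E_u]\ge\kappa p_u\cdot\gamma\cdot(1-2\kappa)\ge\tfrac12\kappa\gamma\min(1,w_u).
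\]
On $E_u$, the node $u$ is the only promoted node of~$S$, so these events are disjoint. One of them therefore occurs with probability at least $\kappa\gamma\tau/2$. Fix the corresponding~$u$. All its neighbors listened, so after this slot $w_u\ge1$ and $W_u\le\lambda/\gamma\le h_0$.

\medskip\noindent\textit{Stage 2: the candidate suppresses its neighbors ($L_1$ slots).}
Suppose $w_u\ge1$ and $W_u\le h_j$, where $0\le j<L_1$. By~\eqref{eq:silent}, with probability at least $\sigma/2$ the node $u$ beeps and all its neighbors listen. Condition on this event. Each neighbor hears silence with probability at most $\eps\le\frac12-\gamma$. By~\eqref{eq:factor} and linearity of expectation, the conditional expectation of $W_u'$ is at most
\[
(1-2\gamma^2)h_j+\xi\le\big(1-\tfrac32\gamma^2\big)h_j,
\]
where we take $\xi\le\gamma^2h_{L_1}/2$. By Markov's inequality, $W_u'>h_{j+1}$ has conditional probability at most $(1-\frac32\gamma^2)/(1-\gamma^2)\le1-\gamma^2/2$. The weight of $u$ does not change. Repeating this argument, with probability at least $(\sigma\gamma^2/4)^{L_1}$ the stage ends with $w_u\ge1$ and $W_u\le h_{L_1}$.

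\medskip\noindent\textit{Stage 3: the candidate gains weight ($L_2$ slots).}
We ask that in each slot all of $\neigh_u^+$ listens and $u$ hears silence. As long as this happens, $W_u\le\lambda^{L_2}h_{L_1}\le\gamma/4$. By~\eqref{eq:silent}, each slot then goes as asked with probability at least $\gamma\sigma(1-\eps)\ge\gamma\sigma/2$. At the end $w_u\ge\min(\Lambda,\lambda^{L_2})\ge4/\gamma$, provided $\Lambda_0\ge4/\gamma$. Hence $r_u\le1/2$.

\medskip
The lemma follows with $q=(\kappa\gamma\tau/2)(\sigma\gamma^2/4)^{L_1}(\gamma\sigma/2)^{L_2}$.
\end{proof}

\begin{lemma}\label{lem:congestion}
Every node $v$ satisfies $\E\Phi_v'\le2\Phi_v$. If the open nodes of $\neigh_v^+$ have total weight less than~$\tau$, then $\E\Phi_v'\le e^{-\tau}\Phi_v$.
\end{lemma}

\begin{proof}
Write $A=1+W_v$ and $B=1+1/w_v$. By~\eqref{eq:holder}, $\E\Phi_v'\le(\E A')^{1/2}(\E B')^{\alpha}$. Lemma~\ref{lem:drift}(i) gives $\E A'\le2A$ and $\E B'\le2B$, and the first claim follows.

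For the second claim, apply Lemma~\ref{lem:drift}(ii) to the blocked neighbors of $v$ and Lemma~\ref{lem:drift}(i) to the open ones. Taking $\xi\le\tau$, we get
\begin{equation}\label{eq:A}
\E A'\le1+(1-\kappa)W_v+\xi+2\tau\le A-\kappa W_v+3\tau .
\end{equation}

Suppose first that $W_v>\gamma$. Then $W_v\ge\gamma A/2$. Since $3\tau\le\kappa\gamma/4$, inequality~\eqref{eq:A} gives $\E A'\le(1-\kappa\gamma/4)A\le e^{-4\alpha}A$. Therefore
\[
\E\Phi_v'\le e^{-2\alpha}2^{\alpha}\Phi_v\le e^{-\alpha}\Phi_v\le e^{-\tau}\Phi_v .
\]

Suppose next that $W_v\le\gamma$. Then $s_v\ge1-\gamma>\gamma$, so $v$ is itself open. Hence $w_v<\tau\le1$, and $1/w_v\ge B/2$. Since $1/\Lambda\le\xi\le\tau\le\kappa/4$, Lemma~\ref{lem:drift}(iii) gives
\[
\E B'\le B-\kappa B/2+\kappa/4\le e^{-\kappa/4}B .
\]
By~\eqref{eq:A}, $\E A'\le e^{3\tau}A$. As $\alpha\kappa=10\tau$, we conclude that $\E\Phi_v'\le e^{3\tau/2-\alpha\kappa/4}\Phi_v=e^{-\tau}\Phi_v$.
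\end{proof}

We now combine the three lemmas in one potential.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $v$, write $\Phi=\Phi_v$, and define
\[
Z=\min\Big(1,\min_{u\in\neigh_v^+}r_u\Big),\qquad
\Psi=\Phi^{\theta}Z^{1/2},\qquad
\theta=\frac{\min(\kappa,q)}{8L},\qquad c=\frac{\theta\tau}{L}.
\]
We always have $\E Z'\le2Z$. This is trivial if $Z=1$, and otherwise it follows from Lemma~\ref{lem:secure} applied to a node that attains the minimum. With Lemma~\ref{lem:congestion} and~\eqref{eq:holder}, this gives $\E\Psi'\le2\Psi$.

\medskip\noindent\textit{Step 1: the potential contracts.}
We claim that for every configuration there is an $\ell\in\{1,L\}$, determined by the configuration, such that the value $\Psi^{(\ell)}$ after $\ell$ more slots satisfies
\begin{equation}\label{eq:contract}
\E\Psi^{(\ell)}\le e^{-\theta\tau}\Psi+\eta\le e^{-c\ell}\Psi+\eta .
\end{equation}
Here $\eta=2(2/(\gamma\kappa))^{1/2}\Lambda^{-1/8}$, which is $0$ when $\Lambda=\infty$. Let $\zeta=2\xi/(\gamma\kappa)$, which we may assume is less than~$1$. There are four cases, and in the last three we use~\eqref{eq:holder}.
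\begin{itemize}
\item \emph{$Z<\zeta$.} This can happen only for finite~$\Lambda$. Both $1+W_v\le1+\Delta\Lambda$ and $1+1/w_v\le1+\Lambda$ are at most $\Lambda^2$, so $\Phi\le\Lambda^2$. Since $\theta\le1/16$ and $\xi\le\Lambda^{-1/2}$, we get $\E\Psi'\le2\Psi\le2\Lambda^{1/8}\zeta^{1/2}\le\eta$.

\item \emph{$\zeta\le Z<1$.} A node that attains the minimum is secure. Lemma~\ref{lem:secure} gives $\E Z'\le(1-\kappa)Z+\kappa\zeta/2\le(1-\kappa/2)Z$. Hence $\E\Psi'\le2^{\theta}e^{-\kappa/4}\Psi\le e^{-\theta}\Psi$.

\item \emph{$Z=1$, and the open nodes of $\neigh_v^+$ have total weight at least $\tau$.} Take $\ell=L$. Lemma~\ref{lem:chance} gives $\E Z^{(L)}\le1-q/2$, and Lemma~\ref{lem:congestion} gives $\E\Phi^{(L)}\le2^L\Phi$. Hence $\E\Psi^{(L)}\le2^{\theta L}e^{-q/4}\Psi\le e^{-q/8}\Psi\le e^{-\theta}\Psi$.

\item \emph{$Z=1$, and the open nodes of $\neigh_v^+$ have total weight less than $\tau$.} Then $Z'\le Z$, and Lemma~\ref{lem:congestion} gives $\E\Psi'\le e^{-\theta\tau}\Psi$.
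\end{itemize}
As $\tau\le1$, this proves~\eqref{eq:contract}.

\medskip\noindent\textit{Step 2: iteration.}
Let $K=e\,2^L$. We show by induction on $t$ that, for all initial weights and all noise allowed in $\BLle$,
\begin{equation}\label{eq:iterate}
\E\Psi(t)\le K\Big(e^{-ct}\Psi(0)+\eta\sum_{0\le j<t}e^{-cj}\Big).
\end{equation}
For $t<L$ this follows from $\E\Psi(t)\le2^t\Psi(0)$ and $ct\le1$. For $t\ge L$, take the $\ell$ given by Step~1 for the initial configuration. Conditioned on the first $\ell$ slots, the rest of the execution is again an execution in $\BLle$. The induction hypothesis gives
\[
\E\Psi(t)\le K\Big(e^{-c(t-\ell)}\,\E\Psi(\ell)+\eta\sum_{0\le j<t-\ell}e^{-cj}\Big),
\]
and substituting~\eqref{eq:contract} yields~\eqref{eq:iterate}. Since $Z\le\Psi\le\Phi$, we obtain
\begin{equation}\label{eq:EZ}
\E Z(t)=O\big(\Phi(0)e^{-ct}+\Lambda^{-1/8}\big).
\end{equation}

\medskip\noindent\textit{Step 3: a node of small risk stays secure.}
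Condition on the first $t$ slots. Let $u\in\neigh_v^+$ minimize $r_u(t)$, and put $z(j)=\min(1,r_u(t+j))$, so that $z(0)=Z(t)$. The process $z(j)-j\xi/\gamma$ is a supermartingale: when $z(j)<1$ use Lemma~\ref{lem:secure}, and when $z(j)=1$ use $z(j+1)\le1$. Stop it at the first $j$ with $z(j)=1$, or at $j=R$ if that comes earlier. Since $z\ge0$, optional stopping shows that $u$ fails to be secure at some time in $[t,t+R]$ with probability at most $Z(t)+R\xi/\gamma$. Take expectations, and use~\eqref{eq:EZ} and $\xi\le\Lambda^{-1/2}$.
\end{proof}

\begin{corollary}\label{cor:mis}
Run Algorithm~\ref{alg:mis} in $\BLle$ with $\Lambda=\infty$ and all initial weights equal to~$1$. For every node $v$ and every $\delta\in(0,1)$ there is a time $t=O(\log(|\neigh_v|+2)+\log(1/\delta))$ such that $v$ is settled during $[t,\infty)$ with probability at least $1-\delta$. In particular, for every constant~$k$, with probability at least $1-n^{-k}$ the output is one fixed MIS from slot $O(\log n)$ onward.
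\end{corollary}

\begin{proof}
We have $\Phi_v(0)\le2(1+|\neigh_v|)$. Apply Theorem~\ref{thm:main} and let $R\to\infty$. As $\neigh_v^+$ is finite, a node that is settled during $[t,t+R]$ for all $R$ is settled during $[t,\infty)$. For the last claim, take $\delta=n^{-k-1}$ and a union bound.
\end{proof}

Nodes that know a polynomial upper bound on $n$ can therefore all halt after $O(\log n)$ slots. With such a bound they can also do without initialization.

\begin{corollary}\label{cor:stab}
Suppose the nodes know a bound $N\ge\max(n,2)$, and let $k\ge1$ be a constant. For a suitable $\Lambda$, Algorithm~\ref{alg:mis} uses $O(\log N)$ states per node and has the following property in $\BLle$. From any configuration, with probability at least $1-N^{-k}$, the output after $O(\log N)$ slots is an MIS and stays unchanged for the next $N^k$ slots.
\end{corollary}

\begin{proof}
Assume $C\ge1$, and let $\Lambda$ be the least power of $\lambda$ above $\max(\Lambda_0,(3CN^{2k+1})^8)$. There are $O(\log N)$ possible weights, and $\Phi_v(0)\le\Lambda^2$. For $R=N^k$ and a suitable $t=O(\log N)$, each of the three terms in Theorem~\ref{thm:main} contributes at most $N^{-k-1}/3$. Take a union bound over the nodes.
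\end{proof}

The algorithm never uses the slot number. So Corollary~\ref{cor:stab} also covers arbitrary wake-up times, memory faults and topology changes, with time counted from the last such event.

\subsection{Optimality}

The matching lower bound is known~\cite{MRSZ11,BDD25}. We recall a short proof.

\begin{lemma}\label{lem:lb}
Computing an MIS with probability at least $1/2$ takes $\Omega(\log n)$ rounds in $BL$, in $BL_\eps$, and in radio networks with collision detection.
\end{lemma}

\begin{proof}
A radio network with collision detection can simulate $BL$, and nodes in $BL$ can add their own noise. So it suffices to consider a $T$-round radio algorithm. A node's random tape determines $T+1$ bits: in which rounds it transmits if it only ever hears silence, and what it then outputs. Two independent tapes give the same bits with probability at least $2^{-T-1}$. If this happens at the ends of an isolated edge, then neither end hears anything and both give the same output, which is an error. On $\lfloor n/2\rfloor$ disjoint edges the success probability is thus at most $(1-2^{-T-1})^{\lfloor n/2\rfloor}$. Hence $T\ge\log n-O(1)$.
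\end{proof}

Corollary~\ref{cor:mis} and Lemma~\ref{lem:lb} together prove Theorem~\ref{thm:main-inf}.

\section{Applications and Implications}\label{sec:applications}

To run Algorithm~\ref{alg:mis} on some graph, it is enough to emulate a beeping slot on that graph with error probability bounded below~$1/2$ at each listener. The errors may come from the channel or from the emulation itself. We use this for coloring and leader election here, and for radio networks in Section~\ref{sec:radio}. From now on the nodes know~$n$.

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{llll}
\textbf{Task and model} & \textbf{Previous bound} & \textbf{This paper} & \textbf{Lower bound}\\
\hline\hline\\[-2ex]
MIS, $BL_\eps$ & $O(\log^2n)$ \cite{AGL22} & $O(\log n)$ & $\Omega(\log n)$\\
MIS, $BL$ & $O(\log^2n)$ \cite{AABCHK13} & $O(\log n)$ & $\Omega(\log n)$\\
MIS, radio with CD & $O(\log^2n)$ \cite{BDD25} & $O(\log n)$ & $\Omega(\log n)$\\
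MIS, radio without CD & $O(\log^2n\log\Delta)$ \cite{Dav23a,BDD25} & $O(\log n\log\Delta)$ & $\Omega(\log n\log\Delta)$ if $\Delta\ge\log^2n$\\
\hline\\[-2ex]
Coloring, $BL_\eps$ & $O(\Delta\log n+\log^2n)$ \cite{AGL22} & $O(\Delta\log n)$ & $\Omega(n\log n)$ on cliques \cite{CMT17}\\
Leader election, $BL_\eps$ & $O(D\log n+\log^2n)$ \cite{AGL22} & $O(D+\log n)$ & $\Omega(D+\log n)$ \cite{GH13}
\end{tabular}
\caption{\small Round complexities; CD stands for collision detection. Our leader election bound is for graphs of bounded independence, and all other upper bounds hold for every graph. Our bounds that involve $\Delta$ or $D$ assume that the nodes know that parameter.}
\label{tbl:summary}
\end{table}

\subsection{Coloring}

\begin{theorem}\label{thm:color}
If the nodes know $\Delta$, then a $(\Delta+1)$-coloring can be computed with high probability in $O(\Delta\log n)$ slots of $\BLle$.
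\end{theorem}

\begin{proof}
We use the standard reduction to MIS~\cite{Lub86}. Node $v$ hosts virtual nodes $(v,1),\dots,(v,\Delta+1)$, which form a clique. In addition, $(v,i)$ is adjacent to $(u,i)$ for each $u\in\neigh_v$. An MIS of this graph contains exactly one virtual node of each~$v$, and so defines a proper coloring.

One virtual slot takes $\Delta+1$ real slots. In the $i$-th of them, $v$ beeps if and only if $(v,i)$ beeps. A listening $(v,i)$ is told ``beep'' if $v$ heard a beep in that slot or another virtual node of $v$ beeps. This is wrong with probability at most~$\eps$. The virtual graph has at most $n^2$ nodes, and Corollary~\ref{cor:mis} applies to it.
\end{proof}

\subsection{Leader Election}

In leader election, all nodes of a connected graph must output the same identifier, which belongs to exactly one node. Nodes may choose their identifiers at random. We say that $G$ has \emph{bounded independence} if, for a known constant~$\beta$, no ball of radius~$3$ contains an independent set of more than $\beta$ nodes. Unit disk graphs have this property, and their degrees can be arbitrarily large.

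\begin{theorem}\label{thm:le}
Let $G$ be connected and of bounded independence, and suppose the nodes know a bound $D$ on its diameter. Then a leader can be elected with high probability in $O(D+\log n)$ slots of $BL_\eps$.
\end{theorem}

We use MIS computations to extract a connected dominating subgraph of constant degree. On that subgraph we apply two known results.
\begin{itemize}
\item[(A)] Given a 2-hop coloring with $\chi$ colors, an $R$-round message-passing protocol that sends one bit in each direction of each edge in every round can be simulated with high probability in $O(\chi^2\log n)+\max(R,\log n/\Delta)\cdot O(\chi\Delta)$ slots of $BL_\eps$ \cite[Theorem~5.2]{AGL22}. This result builds on~\cite{RS94}.
\item[(B)] Given distinct $O(\log n)$-bit identifiers, a leader can be elected deterministically in $O(D+\log n)$ slots of $BL$~\cite{DBB18}.
\end{itemize}
We also need a standard use of superimposed codes (cf.~\cite{Dav23b}).

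\begin{lemma}\label{lem:strings}
Let $k$ be a constant. Suppose each node holds a set of $O(\log n)$-bit strings, and at most $k$ distinct strings are held in each $\neigh_v^+$. In $O(\log n)$ slots of $BL_\eps$, every $v$ can learn the set of strings held in $\neigh_v^+$. Failure is confined to an event of polynomially small probability that depends only on the noise.
\end{lemma}

\begin{proof}
Fix a binary code of length $m=\Theta(\log n)$ in which, for every string $x$ and any $k$ or fewer other strings, at least $2^{-k-2}m$ positions are $1$ in the codeword of $x$ and $0$ in the others. A random code has this property by Chernoff's inequality and a union bound, if the constant in $m$ is large enough.

Each node beeps the bitwise OR of its codewords. Each position is repeated a constant number of times, so that the majority is corrupted with probability at most $2^{-k-5}$. A node records $1$ where it beeps, and the majority elsewhere. With high probability, fewer than $2^{-k-4}m$ positions are corrupted at each node. In that case, $x$ is held in $\neigh_v^+$ if and only if fewer than $2^{-k-3}m$ positions are $1$ in its codeword and $0$ in the record of~$v$.
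\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:le}]
Choose a constant $Q$ with $\eps'=\eps+\beta^2/Q<1/2$. Let $T=O(\log n)$ be the running time given by Corollary~\ref{cor:mis} for noise $\eps'$ and $\beta n$ nodes.

\medskip\noindent\textit{Clusters.}
Compute an MIS~$I$. Each $a\in I$ draws a random $O(\log n)$-bit name and two uniformly random sequences $f_a,g_a\in\mathbb{Z}_Q^{2T}$. With high probability the names are distinct. By Lemma~\ref{lem:strings}, each $v$ learns these data for all $a\in I\cap\neigh_v^+$. It takes the one with the least name as its \emph{head}. The nodes with head $a$ form the \emph{cluster} of~$a$. By a second use of the lemma, $v$ learns the data of the heads of its neighbors. Both uses have $k\le\beta$.

\medskip\noindent\textit{Connectors.}
For distinct $a,b\in I$, let $X_{ab}$ be the set of nodes with head $a$ that have a neighbor with head~$b$. Each node lies in at most $\beta$ of these sets, and knows which. We run Algorithm~\ref{alg:mis} on the disjoint union of the induced graphs $G[X_{ab}]$. Step $t$ takes $Q$ slots, and the instance $(a,b)$ uses slot $f_a(t)+g_b(t)\bmod Q$.

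Two different instances use the same slot with probability $1/Q$, independently of the earlier steps and of the coins of Algorithm~\ref{alg:mis}. If $X_{ab}$ meets $\neigh_v^+$, then $a$ and $b$ are within distance~$3$ of~$v$, so there are at most $\beta^2$ such instances. A listener at $v$ can err only if its slot is noisy or is shared with another of these instances. (If $v$ must beep in that slot for another instance, it gives the listener an arbitrary observation.) We thus have an execution of $BL_{\le\eps'}$, and after $T$ steps we have an MIS $J_{ab}$ of every $G[X_{ab}]$.

The members of $J_{ab}$ now announce the names of $a$ and $b$, using Lemma~\ref{lem:strings} with $k=\beta^2$. Let $Y_{ab}\subseteq X_{ba}$ be the set of nodes with head $b$ that have a neighbor in $J_{ab}$. Using the second halves of the sequences, compute an MIS $J'_{ab}$ of every $G[Y_{ab}]$ in the same way.

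Let $H$ be the subgraph induced by $I$ and all the sets $J_{ab}$ and $J'_{ab}$. Each $J_{ab}$ and $J'_{ab}$ has at most $\beta$ nodes, and each cluster is adjacent to at most $\beta$ others. So a cluster contains at most $1+2\beta^2$ nodes of~$H$. Each neighborhood meets at most $\beta$ clusters, so $H$ has constant degree. If the clusters of $a$ and $b$ are adjacent, then $J_{ab}$, $Y_{ab}$ and $J'_{ab}$ are nonempty. Any $y\in J'_{ab}$ has a neighbor $x\in J_{ab}$, and the sequence $a,x,y,b$ shows that $a$ and $b$ are within distance~$3$ in~$H$. Hence $H$ is connected and has diameter at most $3D+2$.

\medskip\noindent\textit{Election.}
The nodes outside $H$ now stay silent. A beeping slot of the square graph $H^2$ can be emulated by two slots of $H$, where every node that beeped or heard a beep in the first slot beeps in the second. As the degree is constant, repeating each slot a constant number of times makes each listener's error probability at most~$1/4$. Theorem~\ref{thm:color} on $H^2$ therefore gives a 2-hop coloring of $H$ with $O(1)$ colors in $O(\log n)$ slots.

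The nodes of $H$ draw random $O(\log n)$-bit identifiers. Consider the protocol on $H$ that runs (B) and then floods the winner's identifier bit by bit, in a pipeline. It takes $O(D+\log n)$ rounds with one-bit messages. By (A), applied to $H$ padded with isolated nodes to size~$n$, it can be simulated in $O(D+\log n)$ slots. Finally, $H$ dominates $G$, so one more use of Lemma~\ref{lem:strings} delivers the identifier to all nodes.
\end{proof}

\section{MIS in Radio Networks}\label{sec:radio}

With collision detection, a radio network runs Algorithm~\ref{alg:mis} directly: a node transmits to beep, and reads a message or a collision as a beep. By Corollary~\ref{cor:mis} and Lemma~\ref{lem:lb}, MIS takes $\Theta(\log n)$ rounds in this model. We now prove the rest of Theorem~\ref{thm:radio-inf}.

\subsection{The Simulation}

\begin{theorem}\label{thm:radio}
In a radio network without collision detection whose nodes know $n$ and a degree bound $\Delta\ge2$, an MIS can be computed with high probability in $O(\log n\log\Delta)$ rounds, using one-bit messages. This remains true if each reception is lost independently with a known constant probability $\rho<1$.
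\end{theorem}

\begin{proof}
We emulate one slot of $BL_{\le1/4}$ by a constant number of Decay sweeps~\cite{BGI92}. A sweep has rounds $i=1,\dots,\lceil\log\Delta\rceil+1$, and in round $i$ each beeping node transmits independently with probability $2^{-i}$. A listening node listens throughout, and observes ``beep'' if it receives at least one message.

A listener with no beeping neighbor is always correct. Suppose it has $d\ge1$ beeping neighbors. In round $i=\lceil\log d\rceil+1$ we have $1/4<d2^{-i}\le1/2$, so exactly one of them transmits with probability $d2^{-i}(1-2^{-i})^{d-1}\ge1/8$. Each sweep thus delivers a message with probability at least $(1-\rho)/8$, and a constant number of sweeps brings the error probability down to~$1/4$.

Regard the coins used in the sweeps as part of the noise. The bound holds conditioned on the past and on the coins of Algorithm~\ref{alg:mis}, which is all that $BL_{\le1/4}$ requires. Now apply Corollary~\ref{cor:mis}.
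\end{proof}

If no degree bound is known, taking $\Delta=n$ gives $O(\log^2 n)$ rounds.

\subsection{Optimality}

A lower bound of $\Omega(\log^2 n)$ is known for unrestricted degree~\cite{FFM06,New14,Dav23a}. We give a self-contained proof that also captures the dependence on~$\Delta$. It adapts the argument of Alon, Bar-Noy, Linial, and Peleg~\cite{ABLP91}, from which we take the greedy ordering, the correlation inequality and the averaging over scales.

\begin{theorem}\label{thm:radio-lb}
Let $\log^2 n\le\Delta\le n$. Without collision detection, any radio algorithm that computes an MIS with probability at least $1/2$ on every $n$-node graph of maximum degree at most $\Delta$ takes $\Omega(\log n\log\Delta)$ rounds, even if the nodes know $n$ and~$\Delta$.
\end{theorem}

\begin{proof}
Let $n$ be large and put $d=\min(\Delta,\lfloor\sqrt n\rfloor)$. Then $d\ge\log^2 n$ and $\log d=\Theta(\log\Delta)$. Suppose the algorithm takes $T\le c_0\log n\log d$ rounds, for a small constant $c_0>0$.

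Let $\mu$ be the distribution of a node's random tape, and consider a node that never receives a message. For $i\le T$, let $S_i$ be the set of tapes on which it transmits in round~$i$. Let $S_{T+1}$ be the set of tapes on which it outputs~$1$. Call a multiset of tapes \emph{bad} if no $S_i$ contains exactly one of its elements. If the tapes of a nonempty isolated clique are bad, then by induction on the rounds no node of the clique receives a message. The number of its nodes that output $1$ is then different from one, and the algorithm fails.

Reorder the sets greedily, so that $S_i$ has the least measure outside $S_1\cup\dots\cup S_{i-1}$ among $S_i,\dots,S_{T+1}$. Call this measure $m_i$, and let $M_i=\max_{l\le i}m_l$. Fix $k>0$, and draw a Poisson number of independent tapes, with mean~$k$. Let $j$ be the first index with $km_j>1$, or $j=T+2$ if there is none. Put $U=S_1\cup\dots\cup S_{j-1}$.

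For $i<j$ we have $kM_i\le1$. No tape falls in $U$ with probability $\prod_{i<j}e^{-km_i}\ge\prod_{i<j}e^{-kM_i}$.

For $i\ge j$ we have $kM_i>1$, and $M_i=m_l$ for some $l$ with $j\le l\le i$. By the greedy rule,
\[
\mu(S_i\setminus U)\ge\mu\big(S_i\setminus(S_1\cup\dots\cup S_{l-1})\big)\ge m_l=M_i .
\]
So at least two tapes fall in $S_i\setminus U$ with probability at least $1-(1+kM_i)e^{-kM_i}$. The numbers of tapes in the atoms generated by the sets $S_i$ are independent Poisson variables. The events just described are increasing in these variables, so they are positively correlated by Harris's inequality~\cite{Har60}. They are also independent of the number of tapes in~$U$. Therefore
\[
\Pr[\text{bad}]\ge\exp\Big(-\sum_{i=1}^{T+1}\varphi(kM_i)\Big),\qquad
\varphi(x)=\begin{cases}x,&x\le1,\\-\ln\big(1-(1+x)e^{-x}\big),&x>1.\end{cases}
\]

Since $\varphi(x)=O(\min(x,1/x))$, the sum of $\varphi(kM)$ over all powers of two $k$ is $O(1)$, uniformly in $M\ge0$. There are $\Omega(\log d)$ powers of two in $[\sqrt d,d/10]$. For one of them,
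\[
\Pr[\text{bad}]\ge\exp\big(-O((T+1)/\log d)\big)\ge n^{-1/4},
\]
if $c_0$ is small enough. For this $k$, the number of tapes is zero with probability $e^{-k}\le1/n$, and exceeds $d$ with probability at most $2^{-d}e^{k}\le1/n$. Hence there is an $m\in\{1,\dots,d\}$ such that $m$ independent tapes are bad with probability at least $n^{-1/4}/2$.

Take $\lfloor\sqrt n\rfloor$ disjoint cliques of size~$m$, and add isolated nodes to reach $n$ nodes. On this graph the algorithm succeeds with probability at most $(1-n^{-1/4}/2)^{\lfloor\sqrt n\rfloor}=o(1)$, a contradiction.
\end{proof}

\end{document}
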